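\documentclass[a4paper, oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,bm}
\usepackage[colorlinks=true, citecolor=blue, linkcolor=blue]{hyperref}

\title[Truly sublinear PIR from plain LWE]{Truly sublinear private information retrieval\\ from plain LWE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}

\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\HH}{H}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\iv}[1]{\llbracket {#1} \rrbracket}

\begin{document}

\begin{abstract}
    We construct single-server doubly efficient private information retrieval with server time
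    $N^{1-\Omega(1)}$ on an $N$-bit database, assuming that plain learning with errors (LWE) is hard
    with quasipolynomial parameters. The preprocessing is deterministic and takes time $N^{1+\epsilon}$,
    clients keep no state, and the communication is $N^{o(1)}$. A polynomial saving was previously known
    from Ring-LWE, by Lin, Mook, and Wichs (STOC 2023). From plain LWE, the scheme of Lee (2025)
    saves a polylogarithmic factor.

    The main ingredient is an unconditional data structure that multiplies a fixed tall matrix by a
    Kronecker product of $0/1$ vectors. Its cost per row is an arbitrarily small power of the number of columns.
\end{abstract}

\maketitle

\section{Introduction}

A server holds a database $D\in\{0,1\}^N$, and a client holds an index $i\in[N]$. A \emph{private information
retrieval} (PIR) scheme lets the client learn $D_i$ while hiding $i$ from the server. The notion is due to
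Chor, Goldreich, Kushilevitz, and Sudan \cite{CGKS98}. Kushilevitz and Ostrovsky \cite{KO97} showed that,
under a computational assumption, one server and sublinear communication suffice.

A server that stores only $D$ has to read $\Omega(N)$ bits on every query. Beimel, Ishai, and Malkin
\cite{BIM04} proved this and proposed to encode the database in advance. A scheme with such preprocessing is
\emph{doubly efficient} (a DEPIR) if the client and the server both spend time $o(N)$ per query.

With a single server, DEPIR has been hard to construct. The first candidates \cite{BIPW17, CHR17} used a
secret encoding and new assumptions about permuted codes. Lin, Mook, and Wichs \cite{LMW23} then obtained
polylogarithmic query time from Ring-LWE. Their server evaluates a polynomial on ciphertexts that belong to a
commutative ring, and the ciphertexts of plain LWE have no such structure. The first DEPIR from plain LWE is
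due to Lee \cite{Lee25}, who calls it barely doubly efficient: it uses a common reference string and has
server time $o(N/\log N)$. To our knowledge, it has remained open whether plain LWE gives server time
$N^{1-\Omega(1)}$, even if one assumes subexponential hardness.

\subsection{Our results}

We answer this question positively. Let $\lambda$ be the security parameter, and let $\kappa$ be the larger of
$\lambda$ and the bit length of the database. In the usual regime $\lambda\le\poly(N)$, the factors
$\kappa^{o(1)}$ in the next theorem are $N^{o(1)}$.

We use LWE in dimension $n$ with modulus $n^{O(\log n)}$, against adversaries of size $n^{\log n}$
(Assumption \ref{ass:lwe}). Our schemes are \emph{unkeyed}: the server preprocesses the database by itself,
and there is no setup, common reference string, or client state (Definition \ref{def:depir}).

\begin{theorem} \label{thm:main}
    There is an absolute constant $\delta>0$ for which the following holds under Assumption \ref{ass:lwe}.
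    For every fixed $0<\epsilon\le1$, there is an unkeyed single-server DEPIR for $N$-bit databases with
    preprocessing time $O(N^{1+\epsilon})$ and server time $N^{1-\delta\epsilon}\kappa^{o(1)}$.
    Its communication and client time are $\kappa^{o(1)}$.
\end{theorem}

When the records are long, the work per retrieved bit can be made an arbitrarily small power of the number of
records.

\begin{theorem} \label{thm:records}
    Under Assumption \ref{ass:lwe}, for every fixed $\epsilon>0$ there is a constant $C$ with the following
    property. Databases of $N$ records, each of $L\ge N^C$ bits, have an unkeyed single-server DEPIR with
    preprocessing time $O(LN^C)$ and server time $LN^\epsilon\kappa^{o(1)}$.
    Its communication and client time are $L\kappa^{o(1)}$.
\end{theorem}

Both theorems come from one data structure, which needs no assumption.

\begin{theorem} \label{thm:ds}
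    For every $\epsilon>0$ there are constants $C\ge1$ and $b_0$ with the following property.
    Let $b\ge b_0$, $\rho\ge C\log\log b$, and $L\ge b^{C\rho}$. Any matrix $M\in\{0,1\}^{L\times b^\rho}$
    can be preprocessed deterministically in time $Lb^{C\rho}$ so that, given
    $\bm v_1,\dots,\bm v_\rho\in\{0,1\}^b$, the integer vector
    \[ M(\bm v_1\otimes\cdots\otimes\bm v_\rho) \]
    can be computed deterministically in time $Lb^{\epsilon\rho}$.
\end{theorem}

\subsection{Related works}

\emph{Other models of PIR.}
With several noncolluding servers, polynomial savings in server time are possible without any assumption
\cite{BIM04}. Henzinger and Ragavan \cite{HR26} recently achieved this with one extra bit of storage per
server, and their paper also reviews the known single-server schemes. Another line of work, including that of
Corrigan-Gibbs and Kogan \cite{CK20}, lets each client store a private hint about the database.

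\emph{Black-box barriers.}
Lin, Mook, and Wichs \cite{LMW25} and Hoover, Persiano, and Yeo \cite{HPY26} rule out broad classes of DEPIR
schemes that use cryptography as a black box. Our schemes lie outside these classes. They use the fact that the
homomorphic operations on LWE ciphertexts are explicit integer arithmetic.

\emph{Matrix-vector products.}
Williams \cite{Wil07} showed that preprocessing a matrix over a fixed finite semiring saves two logarithmic
factors in each matrix-vector product. Lee \cite{Lee25} combined this with SimplePIR \cite{HHCMV23}. That is
the work closest to ours, and we share its plan of keeping a standard LWE protocol and speeding up the
server's linear algebra. Larsen and Williams \cite{LW17} obtained a superpolylogarithmic saving over the
Boolean semiring, but a Boolean product does not give the sums that decryption needs.

\emph{Polynomial evaluation with preprocessing.}
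The scheme of \cite{LMW23} uses the data structure of Kedlaya and Umans \cite{KU11}. We need to evaluate
polynomials whose total degree equals their number of variables. For this we use tabulation on Kakeya sets,
due to Bj\"orklund, Kaski, and Williams \cite{BKW19}, together with Hermite interpolation as in Bhargava,
Ghosh, Guo, Kumar, and Umans \cite{BGGKU24}. The two were combined in the form we need by Li \cite{Li26}.

\subsection{Technical overview}

Arrange the database as a tensor and encrypt each coordinate of the index as a unit vector. The server's task
is then to contract the tensor with the columns of these ciphertexts, which is where Theorem \ref{thm:ds}
applies. For this protocol to compress anything, the side length $b$ must exceed the LWE dimension. A table of
polynomial size therefore cannot be indexed by even one whole query vector.

The proof of Theorem \ref{thm:ds} has three steps.

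\begin{enumerate}
    \item \emph{Replace a long vector by a few field elements.}
    We encode $\bm v\in\{0,1\}^b$ by $k=O(\log b)$ polynomials $V_1,\dots,V_k$ in $O(k)$ auxiliary variables.
    A column $j$ of the matrix is encoded by a polynomial $f$ in the same variables. We construct a polynomial
    $G$ of degree $k$ for which $G(V_1,\dots,V_k)$ equals $v_jf$ up to an error. Because $v_j$ is a bit,
    $G$ can take a majority vote, and this makes the error atypical for a notion of degree attached to $j$.
    The errors of all columns together span a small subspace, which we discard. At any one value of the
    auxiliary variables, the computation depends on $\bm v$ only through $k$ field elements.

    \item \emph{Let several vectors share the auxiliary variables.}
    The first step handles $2^{\Theta(k)}$ columns but needs $k^{\Theta(k)}$ rows, so its saving is less than
    polynomial. We apply it to about $\log k$ vectors, at geometrically increasing degrees. The number of
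    columns becomes $k^{\Theta(k)}$, while the number of rows is still $k^{O(k)}$.

    \item \emph{Evaluate the remaining polynomials from tables.}
    Each row now costs roughly one evaluation of a fixed polynomial whose degree and number of variables are
    logarithmic in the number of columns. Tabulating derivatives on a Kakeya set makes these evaluations
    cheap with polynomial space.
\end{enumerate}

The majority polynomial in the first step is a homogeneous relative of the modulus-amplifying polynomials of
Beigel and Tarui \cite{BT94}. The count of monomials of atypical degree is of the kind used by Croot, Lev, and
Pach \cite{CLP17} and by Alman and Williams \cite{AW17}.

\subsection{Discussion}

Theorem \ref{thm:main} does not reach the polylogarithmic time known from Ring-LWE. The constant $\delta$ that
our proof gives is very small, and we have not optimized it. Our method needs more rows than columns, so that
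the errors can be discarded, and it pays at least once for each row. Server time $N^\epsilon$ for one-bit
records from plain LWE remains open.

Theorem \ref{thm:ds} needs $\Omega(\log\log b)$ vectors, and each vector multiplies the cost of the protocol
by roughly the LWE dimension. We therefore take the dimension to be $\kappa^{o(1)}$, which is why we assume
quasipolynomial hardness. Our proof does not give Theorem \ref{thm:main} from polynomial hardness alone.

\section{Preliminaries}

\subsection{Notation}

Logarithms are in base $2$, and $[b]=\{1,\dots,b\}$. The $j$th unit vector is $\bm 1_j$, and $\iv{P}\in\{0,1\}$
is the truth value of $P$. The sum of the entries of an exponent vector $\alpha$ is $|\alpha|$. The entry of
$\bm v_1\otimes\cdots\otimes\bm v_\rho$ at $(j_1,\dots,j_\rho)$ is $v_{1,j_1}\cdots v_{\rho,j_\rho}$.
Running times refer to a word RAM whose word length is logarithmic in the memory used.

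\subsection{PIR and learning with errors}

\begin{definition} \label{def:depir}
    An \emph{unkeyed} single-server PIR scheme with preprocessing consists of four algorithms.
    A deterministic algorithm turns the database into a table. The client, given $\lambda$, the dimensions of
    the database, and an index, samples a query and a secret. The server computes an answer from the query
    with random access to the table. The client decodes the answer using the secret.

    We require that decoding always returns the requested record. We also require that circuits of size
    $\poly(\kappa)$ distinguish the queries for any two indices with advantage at most $\kappa^{-\omega(1)}$.
\end{definition}

Each query uses fresh randomness, so privacy extends to polynomially many queries by a hybrid argument.

For a dimension $n$, let $q=3^{\lceil\log^2n\rceil}$. Let $\chi$ be the discrete Gaussian distribution on
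$\bbZ$ with parameter $2\sqrt n$, conditioned on $[-2n,2n]$.

\begin{assumption} \label{ass:lwe}
    For all large $n$ and all $h\le n^{\log n}$, no circuit of size $n^{\log n}$ distinguishes
    $(A,A\bm s+\bm e)$ from uniform with advantage greater than $n^{-\log n}$.
    Here $A\in\bbZ_q^{h\times n}$ and $\bm s\in\bbZ_q^n$ are uniform, and $\bm e\sim\chi^h$.
\end{assumption}

This is Regev's decisional LWE assumption \cite{Reg09} with quasipolynomial parameters. Of $q$ and $\chi$, we
use only that $q$ is odd, that $\log q=O(\log^2n)$ and $q\ge n^{\log n}$, and that the noise is bounded.

\subsection{Codes and coverings}

Let $\HH$ be the binary entropy function. We use the standard bound
$\sum_{i\le\alpha h}\binom hi\le2^{h\HH(\alpha)}$ for $0<\alpha\le1/2$, and two standard greedy constructions.

\begin{lemma} \label{lem:code}
    In time $2^{O(k)}$ one can find $2^k$ words in $\{0,1\}^{8k}$ at pairwise Hamming distance at least $2k$.
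\end{lemma}
\begin{proof}
    Choose the words one at a time. Each choice excludes at most $2^{8k\HH(1/4)}<2^{7k}$ words.
\end{proof}

\begin{lemma} \label{lem:cover}
    Let $\Gamma$ be an abelian group of order $W$, and let $\Sigma\subseteq\Gamma$ be nonempty.
    In time $\poly(W)$ one can find $\Theta\subseteq\Gamma$ with $\Theta+\Sigma=\Gamma$ and
    $|\Theta|\le(1+\ln W)W/|\Sigma|$.
\end{lemma}
\begin{proof}
    By averaging, some translate of $\Sigma$ contains at least a $|\Sigma|/W$ fraction of the uncovered
    elements. After $\lfloor(W/|\Sigma|)\ln W\rfloor+1$ such choices, fewer than one element is uncovered.
\end{proof}

\subsection{Hermite interpolation}

The following is the Chinese remainder theorem in $\bbF_p[t]$, see \cite[Chapter 5]{GG13}.

\begin{lemma} \label{lem:hermite}
    A polynomial in $\bbF_p[t]$ of degree less than $ph$ can be computed in time $\poly(p,h)$ from its
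    residues modulo $(t-\tau)^h$ for all $\tau\in\bbF_p$.
\end{lemma}

\subsection{Multimodular reduction}

We compute integers from their residues modulo small primes, and these primes must supply roots of unity.

\begin{lemma} \label{lem:primes}
    For every $Q\ge2$ there are $Q$ distinct primes $p\le Q^{O(1)}$ with $p\equiv1\pmod Q$.
    They can be found in time $Q^{O(1)}$.
\end{lemma}
\begin{proof}
    Linnik's theorem \cite{Lin44} says that every invertible residue class modulo $h\ge2$ contains a prime of
    size $h^{O(1)}$. Apply it to the classes $1+iQ$ modulo $Q^2$ for $0\le i<Q$, and find the primes by
    exhaustive search.
\end{proof}

\section{Common framework}

This section contains the two known components of our schemes. We prove both in the form in which we use them.

\subsection{From PIR to Kronecker products}

We use the multidimensional database layout of \cite{KO97}, and we multiply LWE ciphertexts by tensoring them,
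as in \cite{BV11}.

\begin{lemma} \label{lem:pir}
    Let $b^g\le\kappa^2$ and $g=O(\log\log\kappa)$, with $\kappa$ sufficiently large.
    Suppose a data structure for $M\in\{0,1\}^{L\times b^g}$ computes $M(\bm v_1\otimes\cdots\otimes\bm v_g)$
    in time $T\ge L$ for all $\bm v_1,\dots,\bm v_g\in\{0,1\}^b$.
    Under Assumption \ref{ass:lwe}, a server holding this data structure lets a client privately retrieve a
    column of $M$. The server time is $T\kappa^{o(1)}$ besides reading the query, and the communication and
    client time are $(b+L)\kappa^{o(1)}$.
\end{lemma}

\begin{proof}
    Take $n=\lceil2^{(\log\kappa)^{2/3}}\rceil$. Then $q\ge n^{\log n}=\kappa^{\omega(1)}$, while
    $(n\log q)^{O(g)}=\kappa^{o(1)}$. The protocol for column $(j_1,\dots,j_g)$ is as follows.
    \begin{enumerate}
        \item The client samples a uniform $\bm s\in\bbZ_q^n$. For each $\ell\in[g]$ it samples a uniform
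        $A_\ell\in\bbZ_q^{b\times n}$ and $\bm e_\ell\sim\chi^b$, and sends
        \[ C_\ell=\bigl(A_\ell\mid A_\ell\bm s+2\bm e_\ell+\bm 1_{j_\ell}\bigr)\in\bbZ_q^{b\times(n+1)}. \]
        \item The server returns $Y=M(C_1\otimes\cdots\otimes C_g)\bmod q$.
        \item With $\bm s'=(-\bm s,1)$, the client computes $Y(\bm s')^{\otimes g}$, lifts its entries to
        integers in $(-q/2,q/2)$, and outputs their parities.
    \end{enumerate}

    Since $C_\ell\bm s'=\bm 1_{j_\ell}+2\bm e_\ell$, the client obtains the reduction modulo $q$ of the
    integer vector
    \[ M\bigl((\bm 1_{j_1}+2\bm e_1)\otimes\cdots\otimes(\bm 1_{j_g}+2\bm e_g)\bigr). \]
    Its entries have absolute value at most $b^g(4n+1)^g\le\kappa^{2+o(1)}<q/2$, so the lift recovers it.
    Modulo $2$ it is the requested column.

    Given $gb$ LWE samples, multiply them by $2$ and add the unit vectors to the last column. As $q$ is odd,
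    this produces a correctly distributed query, and it maps uniform samples to uniform matrices. Hence every
    query is indistinguishable from uniform, which proves privacy.

    To compute $Y$, the server writes each column of each $C_\ell$ in binary, as a combination of
    $\lceil\log q\rceil$ vectors in $\{0,1\}^b$. By multilinearity it needs
    $((n+1)\lceil\log q\rceil)^g=\kappa^{o(1)}$ calls to the data structure.
    The query has $gb(n+1)$ entries and the answer has $L(n+1)^g$ entries, which gives the remaining bounds.
\end{proof}

\subsection{Evaluation from a Kakeya set}

The next lemma follows Li \cite[Section 3]{Li26}, who builds on \cite{BKW19, BGGKU24}. The curves in its proof
go back to Mockenhaupt and Tao \cite{MT04}.

\begin{lemma} \label{lem:eval}
    For every $\epsilon>0$ there is an integer $B$ with the following property. Let $p\equiv1\pmod{2B}$ be
    prime. Any $F\in\bbF_p[X_1,\dots,X_m]$ of total degree at most $m$ can be preprocessed in time
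    $2^{O_\epsilon(m)}\poly(p)$, and then evaluated at any point of $\bbF_p^m$ in time
    $2^{\epsilon m}\poly(m,p)$.
\end{lemma}

\begin{proof}
    Choose $B$ with $2\HH(1/(2B))\le\epsilon$. After homogenizing, we may assume that $F$ is a form of degree
    $m$ in $m+1$ variables. Put $e=(p-1)/B\ge2$ and $h=\lceil m/B\rceil$. The $e$th powers in $\bbF_p$ take
    $B+1$ values, so the set $\Omega$ of their differences has at most $(B+1)^2$ elements.
    For each $\bm\omega\in\Omega^{m+1}$, store the terms of degree less than $h$ in $F(\bm\omega+\bm X)$.
    This takes time $2^{O_\epsilon(m)}\poly(p)$. Since $h\le m$ and $h-1\le m/B$, the number of terms stored
    at one point is at most
    \[ \binom{m+h}{h-1}\le2^{2m\HH(1/(2B))}\le2^{\epsilon m}. \]

    Given $\bm x\in\bbF_p^{m+1}$, let $g_i(t)=(t+x_i/e)^e-t^e$. This polynomial has degree at most $e-1$,
    and its coefficient of $t^{e-1}$ is $x_i$. Thus $F(\bm g(t))$ has degree at most $m(e-1)<ph$, and its
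    coefficient of $t^{m(e-1)}$ is $F(\bm x)$.

    For each $\tau\in\bbF_p$, the point $\bm\omega=\bm g(\tau)$ lies in $\Omega^{m+1}$, and every coordinate
    of $\bm g(t)-\bm\omega$ is divisible by $t-\tau$. Substituting $\bm X=\bm g(t)-\bm\omega$ into the stored
    terms therefore gives $F(\bm g(t))\bmod(t-\tau)^h$. Lemma \ref{lem:hermite} now recovers $F(\bm g(t))$.
\end{proof}

\section{Reduction for one vector} \label{sec:one}

We first fix two absolute constants. For $0\le x\le27$, the inequality of arithmetic and geometric means gives
$\frac x3(\frac{27-x}{24})^8\le1$, with equality only at $x=3$. By continuity and compactness, there are
$0<\gamma<1$ and $0<\eta\le1/50$, with $1/\eta$ an integer, such that
\begin{equation} \label{eq:constants}
    \frac{x+\eta}{3}\left(\frac{27+2\eta-x}{24}\right)^8\le2^{-2\gamma}
    \qquad\text{if } 0\le x\le27+\eta \text{ and } |x-3|\ge\frac1{40}.
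\end{equation}

In this section, $k\ge2/\eta$ and $b\le2^k$ are integers, and $p>8k$ is prime. We work over $\bbF_p$ with the
$9k$ variables
\[ \bm z=(a_1,\dots,a_k,y_1,\dots,y_{8k}). \]
Let $\cP(D)$ be the space of polynomials in $\bm z$ of total degree at most $D$.

\subsection{A degree for each column}

For $\tau\in[8k]$, define the linear forms
\[ \phi_\tau=\sum_{i=1}^k\tau^{i-1}a_i,\qquad \psi_{\tau,1}=y_\tau,\qquad \psi_{\tau,0}=\phi_\tau-y_\tau. \]
Any $k$ of the forms $\phi_\tau$ are linearly independent, by the Vandermonde determinant.

Take words $\sigma_1,\dots,\sigma_b\in\{0,1\}^{8k}$ from Lemma \ref{lem:code}. For a fixed $j\in[b]$, put
$c_\tau=\psi_{\tau,1-\sigma_j(\tau)}$. Then $(\bm a,\bm c)$ is obtained from $\bm z$ by an invertible linear
change of variables, and $\psi_{\tau,\sigma_j(\tau)}=\phi_\tau-c_\tau$. We call the products
$\bm a^\alpha\bm c^\beta$ the \emph{$j$-monomials}. We write $\deg_j$ for the total degree in $\bm a$ of a
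polynomial expressed in the variables $(\bm a,\bm c)$.

\begin{lemma} \label{lem:forms}
    Let $d=7k+1$. There are forms $P_{i,j}\in\bbF_p[\bm z]$ of degree $d$, for $i\in[k]$ and $j\in[b]$,
    such that
    \[ \deg_j(P_{i,j}-a_i^d)<d \qquad\text{and}\qquad \deg_jP_{i,j'}\le6k \quad\text{for all } j'\ne j. \]
\end{lemma}

\begin{proof}
    For $S\subseteq[8k]$ of size $d$, let $\phi_S=\prod_{\tau\in S}\phi_\tau$. These products are a basis of
    the forms of degree $d$ in $\bm a$, a fact from Chung--Yao interpolation \cite{CY77}. To see it, take a
    nonzero common root of the $k-1$ forms $\phi_\tau$ with $\tau\notin S$. No other $\phi_\tau$ vanishes
    there, so $\phi_S$ is nonzero at this point and every other $\phi_{S'}$ is zero. The products are thus
    independent, and their number $\binom{8k}{d}=\binom{d+k-1}{k-1}$ is the dimension of the space.

    Write $a_i^d=\sum_S\theta_{i,S}\phi_S$ with $\theta_{i,S}\in\bbF_p$, and define
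    \[ P_{i,j}=\sum_S\theta_{i,S}\prod_{\tau\in S}\psi_{\tau,\sigma_j(\tau)}. \]
    Use the variables $(\bm a,\bm c)$ belonging to $j$. Each factor in $P_{i,j}$ is $\phi_\tau-c_\tau$, so the
    part of $P_{i,j}$ that does not involve $\bm c$ is $a_i^d$. This is the first claim.

    If $j'\ne j$, the words $\sigma_j$ and $\sigma_{j'}$ differ in at least $2k$ positions. Each $S$ omits only
    $k-1$ positions, so it contains at least $k+1$ of them. At these positions
    $\psi_{\tau,\sigma_{j'}(\tau)}=c_\tau$. Hence $\deg_jP_{i,j'}\le d-(k+1)=6k$.
\end{proof}

\subsection{The error spaces}

Fix an integer $t\ge1$, called the \emph{scale}, and put $u=kdt$. Let $\cB_j(t)$ be the span of the
$j$-monomials $\bm a^\alpha\bm c^\beta$ with
\[ |\alpha|+|\beta|\le(27+\eta)u \qquad\text{and}\qquad \bigl||\alpha|-3u\bigr|\ge u/40. \]
One ninth of the variables belong to $\bm a$, so a typical monomial of degree $27u$ has $|\alpha|$ close to
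$3u$. The next lemma quantifies this.

\begin{lemma} \label{lem:dimension}
    For every $j\in[b]$, we have $\dim\cB_j(t)\le29u\cdot2^{-2\gamma k}\dim\cP(27u)$.
\end{lemma}

\begin{proof}
    Counting only monomials with $|\alpha|\le3u$ and $|\beta|\le24u$ gives
    \[ \dim\cP(27u)\ge\binom{3u+k}{k}\binom{24u+8k}{8k}\ge\frac{(3u)^k(24u)^{8k}}{k!\,(8k)!}. \]
    Since $u\ge7k^2$ and $k\ge2/\eta$, we have $8k\le\eta u$. So the number of $j$-monomials in $\cB_j(t)$ with
    a given value $|\alpha|=xu$ is at most
    \[
        \frac{(xu+k)^k}{k!}\cdot\frac{((27+\eta-x)u+8k)^{8k}}{(8k)!}
        \le\frac{((x+\eta)u)^k\,((27+2\eta-x)u)^{8k}}{k!\,(8k)!}.
    \]
    By \eqref{eq:constants}, this is at most $2^{-2\gamma k}\dim\cP(27u)$. There are at most $29u$ values of
    $|\alpha|$.
\end{proof}

\subsection{Selecting a bit by majority}

Encode $\bm v\in\{0,1\}^b$ at scale $t$ by the tuple $\bm V=(V_1,\dots,V_k)$ of forms
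\begin{equation} \label{eq:encoding}
    V_i=\sum_{j=1}^bv_jP_{i,j}^{\,t}.
\end{equation}
In the next lemma, the error stays in $\cB_j(t)$ even after multiplication by a polynomial of small degree.
This margin will let us combine different scales.

\begin{lemma} \label{lem:select}
    For every $j\in[b]$ and $f\in\cP(27u)$, there is a polynomial $G\in\bbF_p[\bm z][X_1,\dots,X_k]$, of degree
    at most $k$ in $\bm X$, such that
    \[ \bigl(G(\bm V)-v_jf\bigr)\cdot\cP(\eta u)\subseteq\cB_j(t) \qquad\text{for all } \bm v\in\{0,1\}^b. \]
\end{lemma}

\begin{proof}
    Put $\Delta=dt$, so that $u=k\Delta$. Write $Q_i=P_{i,j}^{\,t}$ and $V_i=v_jQ_i+E_i$. The polynomials
    $Q_i$, $V_i$, and $E_i$ are forms of degree $\Delta$, possibly zero. Lemma \ref{lem:forms} gives
    \begin{equation} \label{eq:gap}
        \deg_j(Q_i-a_i^\Delta)<\Delta,\qquad \deg_jE_i\le6kt\le\Delta-\Delta/7.
    \end{equation}

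    By linearity, it suffices to treat a spanning set of $\cP(27u)$. Consider a $j$-monomial
    $\bm a^\alpha\bm c^\beta$ of total degree at most $27u$. Call it \emph{central} if
    $2u\le|\alpha|\le(3+\frac1{40})u$. In that case
    $\sum_i\lfloor\alpha_i/\Delta\rfloor\ge|\alpha|/\Delta-k\ge k$, so we can write
    \[ \bm a^\alpha\bm c^\beta=\mu\cdot a_{i_1}^\Delta\cdots a_{i_k}^\Delta \]
    with a $j$-monomial $\mu$ and indices $i_1,\dots,i_k$, not necessarily distinct. Replace each central
    monomial by
    \begin{equation} \label{eq:basis}
        \mu\cdot Q_{i_1}\cdots Q_{i_k}.
    \end{equation}
    By \eqref{eq:gap}, this adds only $j$-monomials of the same total degree and smaller $\deg_j$. By induction
    on $\deg_j$, the polynomials \eqref{eq:basis} and the noncentral monomials span $\cP(27u)$.

    If $f$ is a noncentral monomial, take $G=0$. The product of $f$ with a $j$-monomial of degree at most
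    $\eta u$ has $\deg_j$ below $(2+\eta)u$ or above $(3+\frac1{40})u$, so it lies in $\cB_j(t)$.

    Now let $f$ be the polynomial \eqref{eq:basis}. For $S\subseteq[k]$, define
    \[
        \Pi_S(\bm X)=\prod_{h\in S}X_{i_h}\prod_{h\notin S}(Q_{i_h}-X_{i_h}),
        \qquad\text{and take}\qquad G=\mu\sum_{|S|>k/2}\Pi_S.
    \]
    The sum of $\mu\Pi_S$ over all $S\subseteq[k]$ is $f$. There are two cases.
    \begin{itemize}
        \item If $v_j=0$, the error $G(\bm V)-v_jf$ is $\mu\sum_{|S|>k/2}\Pi_S(\bm V)$. Each product in this
        sum has more than $k/2$ factors $V_{i_h}=E_{i_h}$.
        \item If $v_j=1$, the error is $-\mu\sum_{|S|\le k/2}\Pi_S(\bm V)$. Each product in this sum has at
        least $k/2$ factors $Q_{i_h}-V_{i_h}=-E_{i_h}$.
    \end{itemize}
    Every other factor of $\Pi_S(\bm V)$ has $\deg_j$ at most $\Delta$, and $\deg_j\mu=|\alpha|-k\Delta$.
    In both cases, \eqref{eq:gap} shows that the error has $\deg_j$ at most
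    \[ |\alpha|-\frac k2\cdot\frac\Delta7\le\left(3+\frac1{40}-\frac1{14}\right)u. \]
    Its total degree is at most $27u$. Multiplication by an element of $\cP(\eta u)$ raises each of these
    degrees by at most $\eta u\le u/50$. As $\frac1{40}-\frac1{14}+\frac1{50}<-\frac1{40}$, the product lies in
    $\cB_j(t)$.
\end{proof}

\section{Reduction for several vectors}

We now combine the scales and remove the errors. The result is an exact identity in which each summand
depends on the query vectors through only a few field elements.

\begin{theorem} \label{thm:identity}
    Let $k$ be sufficiently large, $b\le2^{\gamma k}$, and $r=\lceil\log k\rceil$. There is an integer
    $R=k^{O(1)}$ such that, with $W=R^{9k}$ and $w=\lceil W/2\rceil$, the following objects exist for every
    prime $p\equiv1\pmod R$:
    \begin{itemize}
        \item a set $Z$ of size $W$ and a matrix $U\in\bbF_p^{[w]\times Z}$;
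        \item linear maps $\Lambda_\zeta\colon(\bbF_p^b)^r\to\bbF_p^{kr}$, for $\zeta\in Z$;
        \item polynomials $G_{i,\bm j,\zeta}$ over $\bbF_p$ in $kr$ variables and of total degree at most $kr$,
        for $i\in[w]$, $\bm j\in[b]^r$, and $\zeta\in Z$.
    \end{itemize}
    For all $\bm v_1,\dots,\bm v_r\in\{0,1\}^b$, $i,i'\in[w]$, and $\bm j\in[b]^r$, they satisfy
    \begin{equation} \label{eq:identity}
        \sum_{\zeta\in Z}U_{i',\zeta}\,G_{i,\bm j,\zeta}\bigl(\Lambda_\zeta(\bm v_1,\dots,\bm v_r)\bigr)
        =\iv{i=i'}\,v_{1,j_1}\cdots v_{r,j_r}.
    \end{equation}
    They can be constructed deterministically in time $k^{O(k)}\poly(p)$.
\end{theorem}

\begin{proof}
    For $\ell\in[r]$, put $t_\ell=(2/\eta)^{\ell-1}$ and $u_\ell=kdt_\ell$. Summing a geometric series gives
    \begin{equation} \label{eq:scales}
        u_1+\cdots+u_{\ell-1}\le\eta u_\ell.
    \end{equation}
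    Let $R=27u_r+1$. Then $R=k^{O(1)}$ and $p>R>8k$, so Section \ref{sec:one} applies. We work in the ring
    \[ \cR=\bbF_p[\bm z]/(z_1^R-1,\dots,z_{9k}^R-1), \]
    whose monomial basis is indexed by the group $\Gamma=\bbZ_R^{9k}$ of order $W$. Polynomials in $\bm z$ are
    read in $\cR$ through the quotient map. Let $\bm V_\ell$ be the encoding \eqref{eq:encoding} of $\bm v_\ell$
    at scale $t_\ell$, and let $\bm X_\ell$ be a block of $k$ variables.

    \emph{Bounding the errors.}
    The exponent vectors of the monomials in $\cP(27u_\ell)$ are distinct modulo $R$, so they form a set
    $\Sigma_\ell\subseteq\Gamma$ of size $\dim\cP(27u_\ell)$. Take $\Theta_\ell$ with
    $\Theta_\ell+\Sigma_\ell=\Gamma$ from Lemma \ref{lem:cover}. Define subspaces of $\cR$ by
    \[ \cE_\ell=\sum_{\theta\in\Theta_\ell}\sum_{j=1}^b\bm z^\theta\cB_j(t_\ell),\qquad \cE=\cE_1+\cdots+\cE_r. \]
    They do not depend on the vectors $\bm v_\ell$. By Lemmas \ref{lem:cover} and \ref{lem:dimension},
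    \[
        \dim\cE\le r\cdot(1+\ln W)W\cdot b\cdot29u_r\cdot2^{-2\gamma k}
        \le k^{O(1)}2^{-\gamma k}W\le W/2
    \]
    for sufficiently large $k$.

    Every $f\in\cR$ can be written as $\sum_{\theta\in\Theta_\ell}\bm z^\theta f_\theta$ with
    $f_\theta\in\cP(27u_\ell)$. Apply Lemma \ref{lem:select} to each $f_\theta$, multiply by $\bm z^\theta$,
    and add the results. For each $j\in[b]$ this gives a polynomial $S_{\ell,j}[f]\in\cR[\bm X_\ell]$ of degree
    at most $k$ such that
    \begin{equation} \label{eq:step}
        \bigl(S_{\ell,j}[f](\bm V_\ell)-v_{\ell,j}f\bigr)\cdot\cP(\eta u_\ell)\subseteq\cE_\ell
        \qquad\text{for all } \bm v_\ell\in\{0,1\}^b.
    \end{equation}

    \emph{Combining the scales.}
    Fix $f\in\cR$ and $\bm j\in[b]^r$. For $0\le\ell\le r$, we construct $F_\ell\in\cR[\bm X_1,\dots,\bm X_\ell]$,
    of degree at most $k$ in each block, such that for all query vectors
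    \begin{equation} \label{eq:induction}
        F_\ell(\bm V_1,\dots,\bm V_\ell)-v_{1,j_1}\cdots v_{\ell,j_\ell}f\in\cE_1+\cdots+\cE_\ell.
    \end{equation}
    Start with $F_0=f$. Given $F_{\ell-1}$, write it as $\sum_\nu f_\nu\nu$, where $f_\nu\in\cR$ and $\nu$ runs
    over the monomials in $\bm X_1,\dots,\bm X_{\ell-1}$ of degree at most $k$ in each block. Set
    \[ F_\ell=\sum_\nu S_{\ell,j_\ell}[f_\nu]\,\nu. \]
    Then $F_\ell(\bm V_1,\dots,\bm V_\ell)-v_{\ell,j_\ell}F_{\ell-1}(\bm V_1,\dots,\bm V_{\ell-1})$ equals
    \[
        \sum_\nu\bigl(S_{\ell,j_\ell}[f_\nu](\bm V_\ell)-v_{\ell,j_\ell}f_\nu\bigr)\,
        \nu(\bm V_1,\dots,\bm V_{\ell-1}).
    \]
    The last factor has degree at most $u_1+\cdots+u_{\ell-1}$ in $\bm z$. By \eqref{eq:scales} and
    \eqref{eq:step}, the sum lies in $\cE_\ell$. With the induction hypothesis, this proves \eqref{eq:induction}.

    \emph{Discarding the errors.}
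    Choose $f_1,\dots,f_w\in\cR$ that are linearly independent modulo $\cE$. Choose a linear map
    $\pi\colon\cR\to\bbF_p^w$ that vanishes on $\cE$ and sends $f_i$ to $\bm 1_i$. Let $G_{i,\bm j}$ be the
    polynomial $F_r$ constructed from $f_i$ and $\bm j$. By \eqref{eq:induction},
    \begin{equation} \label{eq:projected}
        \pi\bigl(G_{i,\bm j}(\bm V_1,\dots,\bm V_r)\bigr)=v_{1,j_1}\cdots v_{r,j_r}\,\bm 1_i.
    \end{equation}
    Let $Z\subseteq\bbF_p^{9k}$ be the set of points whose coordinates are $R$th roots of unity. Since $R$
    divides $p-1$, we have $|Z|=W$, and evaluation on $Z$ is a ring isomorphism $\cR\to\bbF_p^Z$. Let $U$ be the
    matrix of $\pi$ under this isomorphism. Obtain $G_{i,\bm j,\zeta}$ by evaluating the coefficients of
    $G_{i,\bm j}$ at $\zeta$, and put
    \[ \Lambda_\zeta(\bm v_1,\dots,\bm v_r)=\bigl(\bm V_1(\zeta),\dots,\bm V_r(\zeta)\bigr). \]
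    This map is linear by \eqref{eq:encoding}, and \eqref{eq:projected} becomes \eqref{eq:identity}.

    The construction consists of Lemmas \ref{lem:code} and \ref{lem:cover}, a search for the roots of unity,
    and polynomial arithmetic and linear algebra in spaces of dimension $k^{O(k)}$. There are $wb^r=k^{O(k)}$
    pairs $(i,\bm j)$. This gives the stated time.
\end{proof}

\section{Data structure for Kronecker products}

The matrix $U$ in Theorem \ref{thm:identity} may be dense, and applying it could cost more than the identity
saves. We therefore use a Kronecker power of the identity, whose matrix can be applied one factor at a time.

\begin{proof}[Proof of Theorem \ref{thm:ds}]
    Set
    \[ k=\lceil\gamma^{-1}\log b\rceil,\qquad r=\lceil\log k\rceil,\qquad s=\lceil\rho/r\rceil,\qquad m=krs. \]
    We take $C\ge2$ and $b_0$ large, so that $r\le2\log\log b\le\rho$. Then $s\ge C/2$ and $rs\le2\rho$, and
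    \begin{equation} \label{eq:m}
        \rho\log b\le m\le4\gamma^{-1}\rho\log b.
    \end{equation}
    Take $R$, $W$, and $w$ from Theorem \ref{thm:identity}. Note that $W=k^{O(k)}=2^{O(m/s)}$, with an absolute
    constant in the exponent. Put $\epsilon'=\gamma\epsilon/8$, and let $B$ be given by Lemma \ref{lem:eval}
    for $\epsilon'$.

    Append $rs-\rho$ copies of $\bm 1_1$ to the query, and pad $M$ with zero columns accordingly. The columns
    are now indexed by $(\bm j_1,\dots,\bm j_s)\in([b]^r)^s$, and the query splits into $s$ groups
    $\bm v^{(1)},\dots,\bm v^{(s)}$ of $r$ vectors each.

    Split the rows into blocks of $w^s$ rows, padding the last block with zeros. Since $w^s=2^{O(m)}$, we have
    $L\ge b^{C\rho}\ge w^s$ when $C$ is large. So there are at most $2L/w^s$ blocks.

    By Lemma \ref{lem:primes} with $Q=2BRm$, we can choose $m$ distinct primes $p\equiv1\pmod{2BR}$ of size
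    $\poly(m)$. Their product exceeds $2^m\ge b^\rho$, which bounds every entry of the output. By the Chinese
    remainder theorem, it suffices to treat one block modulo one such prime, at the cost of a factor $\poly(m)$.
    We call this block $M'$ and index its rows by $\bm i\in[w]^s$.

    \emph{Preprocessing.}
    Construct and store the objects of Theorem \ref{thm:identity}. For each $\bm\zeta\in Z^s$, form
    \[
        F_{\bm\zeta}\bigl(\bm X^{(1)},\dots,\bm X^{(s)}\bigr)
        =\sum_{\bm i\in[w]^s}\ \sum_{\bm j_1,\dots,\bm j_s\in[b]^r}M'_{\bm i,(\bm j_1,\dots,\bm j_s)}
        \prod_{h=1}^sG_{i_h,\bm j_h,\zeta_h}\bigl(\bm X^{(h)}\bigr).
    \]
    It has $m$ variables and total degree at most $m$. Preprocess it by Lemma \ref{lem:eval}.
    The numbers of polynomials, summands, and monomials are all $2^{O(m)}$. Over all blocks and primes, the time
    is $L2^{O_\epsilon(m)}$, where the hidden constant does not depend on $C$. By \eqref{eq:m}, this is at most
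    $Lb^{C\rho}$ when $C$ is large.

    \emph{Queries.}
    We proceed in three steps.
    \begin{enumerate}
        \item Compute $\Lambda_\zeta(\bm v^{(h)})$ for all $\zeta\in Z$ and $h\in[s]$.
        \item For each $\bm\zeta\in Z^s$, use Lemma \ref{lem:eval} to compute
        \[ x_{\bm\zeta}=F_{\bm\zeta}\bigl(\Lambda_{\zeta_1}(\bm v^{(1)}),\dots,\Lambda_{\zeta_s}(\bm v^{(s)})\bigr). \]
        \item Output $U^{\otimes s}\bm x$, applying $U$ along one coordinate at a time.
    \end{enumerate}
    The entry of the output at $\bm i'\in[w]^s$ is
    \[
        \sum_{\bm i,\bm j_1,\dots,\bm j_s}M'_{\bm i,(\bm j_1,\dots,\bm j_s)}
        \prod_{h=1}^s\Biggl(\sum_{\zeta\in Z}U_{i'_h,\zeta}\,
        G_{i_h,\bm j_h,\zeta}\bigl(\Lambda_\zeta(\bm v^{(h)})\bigr)\Biggr).
    \]
    By \eqref{eq:identity}, only $\bm i=\bm i'$ contributes, and the product is then the entry of
    $\bm v_1\otimes\cdots\otimes\bm v_{rs}$ at $(\bm j_1,\dots,\bm j_s)$. So the output is correct modulo $p$.

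    Up to factors $\poly(m)$, the three steps cost $Wb$, $W^s2^{\epsilon'm}$, and $W^{s+1}$.
    We have $b\le W$ and $W^s\le2^sw^s$. Over all blocks and primes, the query time is therefore at most
    \[
        L\cdot2^s\cdot W\cdot2^{\epsilon'm}\poly(m)
        \le L\cdot2^{(\epsilon'+1/k+O(1/s))m}\poly(m).
    \]
    Since $s\ge C/2$ and $m\ge k\ge\log b_0$, this is at most $L2^{2\epsilon'm}$ when $C$ and $b_0$ are large.
    By \eqref{eq:m}, it is then at most $Lb^{\epsilon\rho}$.
\end{proof}

\section{The schemes}

It remains to choose the shape of the database and apply Lemma \ref{lem:pir}. In both proofs we may assume
that $N$ exceeds a constant depending on $\epsilon$, since otherwise the server can send the whole database.

\subsection{Proof of Theorem \ref{thm:main}}

Let $C$ be the constant of Theorem \ref{thm:ds} for query time $Lb^{\rho/2}$, and put $\delta=1/(4C+4)$. Set
\[
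    \rho=\lceil C\log\log N\rceil,\qquad g=\lceil(C+1)\rho/\epsilon\rceil,\qquad b=\lceil N^{1/g}\rceil.
\]
Then $g=\Theta(\log\log N)$, so $b$ tends to infinity, $b=N^{o(1)}$, and $N\le b^g\le2N$ for large $N$.

Pad the database to $b^g$ bits, and view it as a matrix with $L=b^{g-\rho}$ rows and $b^\rho$ columns.
We have $\rho\ge C\log\log b$, and $L\ge b^{C\rho}$ because $g\ge(C+1)\rho$. Theorem \ref{thm:ds} preprocesses
this matrix in time
\[ Lb^{C\rho}\le b^{(1+\epsilon)g}=O(N^{1+\epsilon}). \]

Given $g$ vectors in $\{0,1\}^b$, apply the data structure to the last $\rho$ of them. Then contract the
resulting $L$ integers with the other $g-\rho$ vectors, one at a time, in total time $O(L)$. This computes the
inner product of the database with the Kronecker product of all $g$ vectors. Since $g\le2(C+1)\rho/\epsilon$,
we have $\rho/2\ge\delta\epsilon g$, so the time is
\[ O(b^{g-\rho/2})=O(N^{1-\delta\epsilon}). \]
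Lemma \ref{lem:pir}, applied to the database as a matrix with one row, now gives the scheme.
\hfill\qedsymbol

\subsection{Proof of Theorem \ref{thm:records}}

Let $C_0$ be the constant of Theorem \ref{thm:ds} for the given $\epsilon$, and put $C=2C_0$. Set
$\rho=\lceil C_0\log\log N\rceil$ and $b=\lceil N^{1/\rho}\rceil$, so that $N\le b^\rho\le2N$ for large $N$.
Let $M$ be the $L\times b^\rho$ matrix whose columns are the records, padded with zero columns.

Since $L\ge N^C\ge b^{C_0\rho}$, Theorem \ref{thm:ds} preprocesses $M$ in time at most $LN^C$ and answers each
query in time $O(LN^\epsilon)$. Apply Lemma \ref{lem:pir} with $g=\rho$. As $b\le L$, the communication and
client time are $L\kappa^{o(1)}$, and the server time is $LN^\epsilon\kappa^{o(1)}$.
\hfill\qedsymbol

\begin{thebibliography}{99}

\bibitem{AW17}
J.~Alman and R.~Williams.
Probabilistic rank and matrix rigidity.
In \emph{STOC}, 2017.

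\bibitem{BT94}
R.~Beigel and J.~Tarui.
On ACC.
\emph{Comput. Complexity}, 4, 1994.

\bibitem{BIM04}
A.~Beimel, Y.~Ishai, and T.~Malkin.
Reducing the servers' computation in private information retrieval: PIR with preprocessing.
\emph{J. Cryptology}, 17(2), 2004.

\bibitem{BGGKU24}
V.~Bhargava, S.~Ghosh, Z.~Guo, M.~Kumar, and C.~Umans.
Fast multivariate multipoint evaluation over all finite fields.
\emph{J. ACM}, 71(3), 2024.

\bibitem{BKW19}
A.~Bj\"orklund, P.~Kaski, and R.~Williams.
Generalized Kakeya sets for polynomial evaluation and faster computation of fermionants.
\emph{Algorithmica}, 81(10), 2019.

\bibitem{BIPW17}
E.~Boyle, Y.~Ishai, R.~Pass, and M.~Wootters.
Can we access a database both locally and privately?
In \emph{TCC}, 2017.

\bibitem{BV11}
Z.~Brakerski and V.~Vaikuntanathan.
Efficient fully homomorphic encryption from (standard) LWE.
In \emph{FOCS}, 2011.

\bibitem{CHR17}
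R.~Canetti, J.~Holmgren, and S.~Richelson.
Towards doubly efficient private information retrieval.
In \emph{TCC}, 2017.

\bibitem{CGKS98}
B.~Chor, O.~Goldreich, E.~Kushilevitz, and M.~Sudan.
Private information retrieval.
\emph{J. ACM}, 45(6), 1998.

\bibitem{CY77}
K.~C. Chung and T.~H. Yao.
On lattices admitting unique Lagrange interpolations.
\emph{SIAM J. Numer. Anal.}, 14(4), 1977.

\bibitem{CK20}
H.~Corrigan-Gibbs and D.~Kogan.
Private information retrieval with sublinear online time.
In \emph{EUROCRYPT}, 2020.

\bibitem{CLP17}
E.~Croot, V.~F. Lev, and P.~P. Pach.
Progression-free sets in $\mathbb Z_4^n$ are exponentially small.
\emph{Ann. of Math.}, 185(1), 2017.

\bibitem{GG13}
J.~von~zur Gathen and J.~Gerhard.
\emph{Modern Computer Algebra}.
Cambridge University Press, third edition, 2013.

\bibitem{HHCMV23}
A.~Henzinger, M.~M. Hong, H.~Corrigan-Gibbs, S.~Meiklejohn, and V.~Vaikuntanathan.
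One server for the price of two: Simple and fast single-server private information retrieval.
In \emph{USENIX Security}, 2023.

\bibitem{HR26}
A.~Henzinger and S.~Ragavan.
Doubly-efficient private information retrieval from modular forms.
arXiv:2611.11859, 2026.

\bibitem{HPY26}
A.~Hoover, G.~Persiano, and K.~Yeo.
Lower bounds for PIR with preprocessing from blackbox cryptography.
arXiv:2607.06451, 2026.

\bibitem{KU11}
K.~S. Kedlaya and C.~Umans.
Fast polynomial factorization and modular composition.
\emph{SIAM J. Comput.}, 40(6), 2011.

\bibitem{KO97}
E.~Kushilevitz and R.~Ostrovsky.
Replication is not needed: Single database, computationally-private information retrieval.
In \emph{FOCS}, 1997.

\bibitem{LW17}
K.~G. Larsen and R.~Williams.
Faster online matrix-vector multiplication.
In \emph{SODA}, 2017.

\bibitem{Lee25}
K.~Lee.
Barely doubly-efficient SimplePIR.
Cryptology ePrint Archive, Paper 2025/1305, 2025.

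\bibitem{Li26}
B.~Li.
Counting perfect matchings and Hamiltonian cycles faster.
In \emph{ICALP}, volume 374 of \emph{LIPIcs}, pages 138:1--138:16, 2026.

\bibitem{LMW23}
W.-K. Lin, E.~Mook, and D.~Wichs.
Doubly efficient private information retrieval and fully homomorphic RAM computation from ring LWE.
In \emph{STOC}, 2023.

\bibitem{LMW25}
W.-K. Lin, E.~Mook, and D.~Wichs.
Black box crypto is useless for doubly efficient PIR.
In \emph{EUROCRYPT}, 2025.

\bibitem{Lin44}
Yu.~V. Linnik.
On the least prime in an arithmetic progression, I and II.
\emph{Mat. Sbornik}, 15(57), 1944.

\bibitem{MT04}
G.~Mockenhaupt and T.~Tao.
Restriction and Kakeya phenomena for finite fields.
\emph{Duke Math. J.}, 121(1), 2004.

\bibitem{Reg09}
O.~Regev.
On lattices, learning with errors, random linear codes, and cryptography.
\emph{J. ACM}, 56(6), 2009.

\bibitem{Wil07}
R.~Williams.
Matrix-vector multiplication in sub-quadratic time (some preprocessing required).
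In \emph{SODA}, 2007.

\end{thebibliography}

\end{document}
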